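\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\FF{\mathbb{F}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\Oc{\mathcal{O}}
\def\Pc{\mathcal{P}}
\def\Vc{\mathcal{V}}
\def\gen{\mathfrak{g}}
\def\hb{\mathbf{h}}
\def\Lb{\mathbf{L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The cuspidal spectrum of a curve modulo $\ell$}
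\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

Fix a smooth, projective, geometrically connected curve $X$ of genus $g$ over $\FF_q$ and a prime $\ell\nmid q$, and put $k=\overline\FF_\ell$. An unramified \emph{cusp form modulo $\ell$} for $GL_n$ is a $k$-valued function on the set of rank $n$ vector bundles on $X$ whose constant terms vanish. It follows from L.~Lafforgue's theorem \cite{La} that the Hecke eigenvalues of a cusp eigenform come from a semisimple representation $\rho:\pi_1(X)\to GL_n(k)$. We call such a $\rho$ \emph{cuspidal}. In characteristic $0$ the cuspidal representations are the irreducible ones. Modulo $\ell$ there are others, and to complete the Langlands correspondence one has to say which.

\vskip .2cm

That irreducible representations should be cuspidal is the analog of Serre's conjecture studied by de Jong \cite{dJ} and B\"ockle--Khare \cite{BK}, and established by Gaitsgory \cite{Ga}. For reducible representations the question belongs to the theory of Eisenstein congruences. For $GL_2$ over $\QQ$ it is governed by Bernoulli numbers \cite{Rib, BM}. Over function fields, Fakhruddin, Khare and Patrikis \cite{FKP} lift many reducible representations to cusp forms of characteristic $0$, but they must add ramification, and their hypotheses exclude, for instance, the trivial representation. The local form of the question was answered by Vign\'eras \cite{Vi}.

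\vskip .2cm

We solve the global problem when $\FF_q$ contains the $\ell$th roots of unity and $\ell>2n$. For two representations put
\[
(\sigma,\tau)\,=\,-\operatorname{ord}_{T=1}L(\sigma^\vee\otimes\tau,T),
\]
where the Rankin--Selberg $L$-function is an element of $k(T)$. On irreducible representations these integers form the Cartan matrix of a graph, possibly with loops. A semisimple representation is an element of the root lattice of this graph. Theorem \ref{thm:main} says that \emph{it is cuspidal if and only if it is a positive root}. The irreducible representations are the simple roots.

\vskip .2cm

For example, the trivial representation of rank $n\geqslant2$ is cuspidal exactly when $\ell$ divides the class number of $X$. Every real root which is not simple gives a cusp form whose eigenvalues lift to no unramified cusp form of characteristic $0$. If $g\geqslant 2$, every semisimple representation of rank less than $\ell/2$ becomes cuspidal after a constant field extension of degree prime to $\ell$.

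\vskip .2cm

When $q=1$ in $k$, the cusp forms are the functions supported on indecomposable bundles. As Ringel observed for modules \cite{Rin}, such functions form a Lie algebra under the Hall commutator. Crawley-Boevey \cite{CB} used $\mathfrak{sl}_2$-triples in Lie algebras of this kind to prove Kac's theorem for weighted projective lines; see \cite{Sch} for the Lie algebras expected for general curves. In these works a root is a class in the Grothendieck group of sheaves. Here it is a system of Hecke eigenvalues. Whittaker coefficients show that a zero of an $L$-function produces a nonzero bracket. At a pole we construct lowering operators from the cobracket, and these realize the Weyl group. From the theory in characteristic $0$ we use the spectral decomposition and the exchange relations of the Hall algebra \cite{Ka, KSV}.

\vskip .2cm

We do not treat ramified forms, the case $q\not\equiv1\bmod\ell$, or the primes $\ell\leqslant 2n$. For lifting to characteristic $0$ we obtain only a necessary condition.

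\vskip .2cm

Section 1 reduces the recognition of a set of roots to four properties. Section 2 describes the bracket, the cobracket and the Whittaker coefficients of cusp forms. In Section 3 we introduce the graph, state the theorem with its corollaries, and work out the case of genus $1$. The four properties are verified in Section 4.

\section{Generalities on root systems}

\subsection{Positive roots}

Let $I$ be a set with a symmetric bilinear form $\ZZ[I]\times\ZZ[I]\to\ZZ$ such that, for $\sigma\neq\tau$ in $I$,
\begin{equation}\label{eq:cartan}
(\sigma,\tau)\leqslant0,\qquad (\sigma,\sigma)\in\{2,0,-2,\dots\}.
\end{equation}
We join $\sigma$ and $\tau$ if $(\sigma,\tau)\neq0$. Call $\sigma$ \emph{real} if $(\sigma,\sigma)=2$, and in this case put $s_\sigma\rho=\rho-(\sigma,\rho)\sigma$. A nonzero $\rho\in\NN[I]$ is \emph{fundamental} if its support is connected and $(\sigma,\rho)\leqslant0$ for all $\sigma\in I$.

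\begin{df}
A \emph{positive root} is an element obtained from a real $\sigma\in I$, or from a fundamental element, by a sequence of reflections $\rho\mapsto s_\tau\rho$ with $\tau$ real and $(\tau,\rho)<0$. In the first case the root is called \emph{real}.
\end{df}

These are the positive roots of Kac \cite{Kac1}. We need the following part of the classification of graphs \cite{Kac1, Kac2}. Suppose that $\rho\in\NN[I]$ has connected nonempty support $J$ and that $(\sigma,\rho)=0$ for all $\sigma\in J$. Then either $J=\{\sigma\}$ with $(\sigma,\sigma)=0$, or $J$ is an extended Dynkin diagram with real vertices and $\rho-\sigma$ is a real positive root for every $\sigma\in J$.

\subsection{A characterization of the set of roots}

Let $\rk:\ZZ[I]\to\ZZ$ be a linear function with $1\leqslant\rk\sigma\leqslant n$ for $\sigma\in I$.

\begin{prop}\label{prop:axioms}
Let $C$ be a set of nonzero elements of $\NN[I]$ of rank at most $n$. Assume the following, (C3) and (C4) being required only when the element in the conclusion has rank at most $n$.
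\begin{itemize}
\item[(C1)] $I\subset C$.
\item[(C2)] Every element of $C$ has connected support.
\item[(C3)] Let $\rho\in C$ and $\sigma\in I$. If $(\sigma,\rho)<0$, or if $\rho\in\NN\sigma$ and $(\sigma,\sigma)=0$, then $\rho+\sigma\in C$.
\item[(C4)] If $\rho\in C$, $\sigma$ is real and $\rho\neq\sigma$, then $s_\sigma\rho\in C$.
\end{itemize}
Then $C$ is the set of positive roots of rank at most $n$.
\end{prop}

\begin{proof}
Let $\rho\in C$ be neither fundamental nor in $I$. By (C2) there is a $\sigma$ with $(\sigma,\rho)>0$, and $\sigma$ is real by \eqref{eq:cartan}. Then $s_\sigma\rho\in C$ has smaller rank, so $\rho$ is a root by induction.

Conversely, by (C1) and (C4) the set $C$ contains the real roots of rank at most $n$, and it suffices to treat a fundamental $\rho$. We follow \cite[Lemma 5.3]{Kac2}. Choose $\beta\in C$ maximal with $\gamma=\rho-\beta\in\NN[I]$, and suppose $\gamma\neq0$. By (C3), $(\sigma,\beta)\geqslant0$ for $\sigma$ in the support of $\gamma$. Since $\rho$ has connected support, $\beta$ has the same support as $\rho$. Let $J$ be a connected component of the support of $\gamma$, and let $\beta_J,\gamma_J$ be the restrictions to $J$. For $\sigma\in J$,
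\[
(\sigma,\beta_J)\geqslant(\sigma,\beta)\geqslant0,\qquad (\sigma,\gamma_J)=(\sigma,\rho)-(\sigma,\beta)\leqslant0.
\]
Computing $(\beta_J,\gamma_J)$ in two ways shows that all these inequalities are equalities. Hence $J$ is the support of $\rho$, and $(\sigma,\rho)=0$ on $J$. If $J$ is a single vertex, then $\rho\in C$ by the second case of (C3). Otherwise $\rho-\sigma$ is a real root with $(\sigma,\rho-\sigma)=-2$, and the first case applies.
\end{proof}

\section{The Hall algebra modulo $\ell$}

From now on $\ell$ divides $q-1$, and $n$ is an integer with $\ell>2n$. Let $O$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$, uniformizer $\lambda$ and fraction field $K$. We replace $K$ by a finite extension when necessary, and choose $q^{1/2}\equiv1\bmod\lambda$.

\subsection{The product and the Hecke operators}

For $S=O,K,k$ let $H_S=\bigoplus_rH_S^{(r)}$ be the module of finitely supported $S$-valued functions on isomorphism classes of vector bundles, graded by the rank $r$ and also by the degree. Writing $\chi=\dim\Hom-\dim\Ext^1$, the Hall product is
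\[
(f*h)(V)=\sum_{U\subset V}q^{\chi(V/U,U)/2}f(U)\,h(V/U).
\]
By the Satake isomorphism, $H_S^{(r)}$ is a module over the Hecke algebra
\[
A^{(r)}=\bigotimes_{x\in X}O[z_{x,1}^{\pm1},\dots,z_{x,r}^{\pm1}]^{S_r}.
\]
We put $\deg z_{x,a}=\deg x$, so that an operator of degree $d$ raises degrees by $d$. The product and the normalized constant term are linear with respect to $A^{(r+s)}\to A^{(r)}\otimes A^{(s)}$, see \cite[\S2.5]{KSV}. For $j\neq0$ let $P_{x,j}=\sum_az_{x,a}^j$. Since $q=1$ in $k$, for $j>0$ the operator $P_{x,j}$ acts on $H_k$ by summation over subsheaves with quotient $\Oc_X/\mathfrak m_x^j$, and $P_{x,-j}$ acts by summation over overbundles with this quotient. The element $Z_x=\prod_az_{x,a}$ acts by tensoring bundles with $\Oc_X(x)$.

\begin{lemma}
For each $x$, the module $H^{(r)}_O$ is finitely generated over the factor of $A^{(r)}$ at $x$.
\end{lemma}

\begin{proof}
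By induction the products of functions of smaller rank form a finitely generated submodule. It contains $1_V$ whenever two consecutive Harder--Narasimhan slopes of $V$ differ by more than $2g-2$. The other bundles are finite in number modulo $Z_x$.
\end{proof}

Thus the Hecke algebra acts through a noetherian quotient. An \emph{eigensystem} is a $k$-point of $A^{(r)}$, and $\Supp M$ denotes the set of eigensystems in the support of a module $M$. The \emph{twist} by $y\in k^\times$ multiplies $z_{x,a}$ by $y^{\deg x}$.

\subsection{Cusp forms}

The constant term of $h\in H_k$ at $(U,W)$ is the average of $h$ over $\Ext^1(W,U)$. The group $\FF_q^\times$ acts freely on the nonzero extensions and preserves their middle terms. So the constant term is
\[
\Delta_0h\,(U,W)=h(U\oplus W),
\]
and a cusp form over $k$ is a function supported on indecomposable bundles. Let $\widehat\gen^{(r)}$ be the space of all cusp forms of rank $r$, and $\gen^{(r)}$ the subspace of those with finite support. There are finitely many indecomposable bundles of given rank and degree. Hence $\gen^{(r)}$ is a finitely generated graded $k[Z_x^{\pm1}]$-module, and $\Supp\gen^{(r)}$ is a finite union of orbits under twisting.

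\begin{lemma}
An eigensystem belongs to a nonzero eigenform in $\widehat\gen^{(r)}$ if and only if it lies in $\Supp\gen^{(r)}$.
\end{lemma}

\begin{proof}
The annihilator of $\gen^{(r)}$ is graded, so it kills $\widehat\gen^{(r)}$. Conversely, for $\zeta\in k^\times$ the map $h\mapsto\sum_{i\in\ZZ}\zeta^{-i}Z_x^ih$ embeds the finite-dimensional module $\gen^{(r)}/(Z_x-\zeta)\gen^{(r)}$ into $\widehat\gen^{(r)}$.
\end{proof}

\subsection{The bracket and the cobracket}

Consider now functions on all coherent sheaves, and omit the power of $q$ in the Hall product, which changes nothing over $k$. Let $\Delta h(U,W)$ be the average of $h$ over $\Ext^1(W,U)$. This coproduct is coassociative. Green's theorem (\cite{Gr}, \cite[\S2.4]{KSV}) says that it is multiplicative for the rule
\begin{equation}\label{eq:green}
(a\otimes b)(c\otimes d)=q^{\chi(b,c)}\,ac\otimes bd.
\end{equation}
In particular $\Delta_0:H_k\to H_k\otimes H_k$ is an algebra homomorphism.

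Put $h^0=h\otimes1+1\otimes h$. If $h$ is $O$-valued and supported on indecomposable sheaves, then $\Delta h=h^0+(q-1)Dh$. Here $Dh(U,W)$ is, up to a power of $q$, the sum of $h$ over the projective space of $\Ext^1(W,U)$. This makes sense over $k$ too, and we define
\[
\delta h\,(U,W)=Dh(U,W)-Dh(W,U).
\]

\begin{prop}\label{prop:cobracket}
Let $f,h$ be $k$-valued functions on indecomposable sheaves, each of fixed rank and degree. Then $[f,h]$ is supported on indecomposable sheaves, $\delta h$ is supported on pairs of such sheaves, and
\begin{equation}\label{eq:cocycle}
\delta[f,h]=[f^0,\delta h]-[h^0,\delta f]+(2-2g)\rk(f)\rk(h)\,(h\otimes f-f\otimes h).
\end{equation}
\end{prop}

\begin{proof}
This is the usual passage to the quasi-classical limit \cite{Dr}. Lift $f,h$ to $O$ without changing their supports. Modulo $q-1$ the commutator is primitive. So $[f,h]=c+(q-1)u$, where $c$ is supported on indecomposables and $u$ is $O$-valued. By \eqref{eq:green}, modulo $(q-1)^2$,
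\[
\Delta[f,h]\equiv[f,h]^0+(q-1)\bigl([f^0,Dh]-[h^0,Df]+\chi(f,h)\,h\otimes f-\chi(h,f)\,f\otimes h\bigr).
\]
Subtract the same identity with the factors exchanged, divide by $q-1$ and reduce. The term in $u$ disappears because $\Delta$ is cocommutative modulo $q-1$. By Riemann--Roch we get \eqref{eq:cocycle}.

For nonzero $U,V,W$, coassociativity gives $Dh(U\oplus V,W)=Dh(U,V\oplus W)$ in $k$. Three applications give $Dh(U\oplus V,W)=Dh(W,U\oplus V)$, whence the assertion about $\delta h$.
\end{proof}

Let $t_{x,j}$ be the characteristic function of $\Oc_X/\mathfrak m_x^j$. The number of automorphisms of this sheaf, divided by $q-1$, equals $\deg x$ in $k$. Hence for $h\in\gen$ we have $[h,t_{x,j}]=P_{x,j}h$ and
\begin{equation}\label{eq:torsion}
\delta h=\delta'h+\sum_{x,\ j>0}\deg x\cdot\bigl(P_{x,-j}h\otimes t_{x,j}-t_{x,j}\otimes P_{x,-j}h\bigr),
\end{equation}
where $\delta'h$ is supported on pairs of nonzero bundles.

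In ranks less than $\ell$, \emph{the map $\delta'$ is Hecke-linear}. Indeed, $\delta t_{x,j}=0$ by duality for torsion sheaves. So \eqref{eq:cocycle} shows that $\delta'$ commutes with $P_{x,j}$ for $j>0$. It clearly commutes with $Z_x^{\pm1}$, and these elements generate the Hecke algebra by Newton's identities.

\subsection{Whittaker coefficients}

Let $\Omega$ be the canonical bundle. For a function $h$ of rank $r$, let $\Wh(h)$ be its first Whittaker coefficient. It is the average of $h$, against a nondegenerate character, over the successive extensions of $\Omega^{r-1},\dots,\Omega,\Oc_X$. It depends only on the component of $h$ of degree $d_r=r(r-1)(g-1)$.

\begin{prop}\label{prop:whittaker}
(a) If a cusp form $h$ over $k$ or $K$ satisfies $\Wh(ah)=0$ for all Hecke operators $a$, then $h=0$.

(b) Let $f\in H_k^{(r)}$, $h\in H_k^{(s)}$, and put $h^\Omega(W)=h(W\otimes\Omega^r)$. Then
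\[
\Wh(f*h)=\sum_{j\geqslant0}(\Wh\otimes\Wh)\bigl(M_j(f\otimes h^\Omega)\bigr),
\]
where $M_j\in A^{(r)}\otimes A^{(s)}$ has bidegree $(j,-j)$ and
\[
\sum_jM_jT^j=\prod_{x,a,b}\bigl(1-T^{\deg x}z_{x,a}\otimes z_{x,b}^{-1}\bigr).
\]
\end{prop}

\begin{proof}
(a) The Fourier expansion \cite{Sha} recovers $h$ from its Whittaker function. Its proof uses only Fourier inversion on finite $\FF_q$-vector spaces, so it is valid over $k$. Shintani's recursion \cite{Shi} is unitriangular up to powers of $q^{1/2}$. It therefore expresses every value of the Whittaker function as $\Wh(ah)$ with $a\in A^{(r)}$.

(b) Over $K$, with $q^{-j}M_j$ in place of $M_j$ and a power of $q^{1/2}$ in front, this is the formula for the Whittaker coefficient of an Eisenstein series \cite{CS, Shd}. The coefficients of Eisenstein series span $H_K$, see (S1) below. So the formula holds on $H_O$, and we reduce it modulo $\lambda$.
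\end{proof}

By (a), a cusp eigenform is determined up to a scalar by its eigensystem. We always normalize it by $\Wh=1$.

\section{The Galois picture}

\subsection{Eigensystems as representations}\label{sec:eigensystems}

Representations of $\pi_1(X)$ are assumed continuous. A semisimple representation $\rho$ over $k$ defines an eigensystem, in which the $z_{x,a}$ are the eigenvalues of $\rho(\Fr_x)$. By the theorems of Chebotarev and Brauer--Nesbitt the eigensystem determines $\rho$, and we identify the two. We write direct sums additively and denote the twist by $\rho_y$.

By \cite{La}, the cusp eigenforms of characteristic $0$ and rank at most $n$ are the twists of finitely many forms $e_\pi$, indexed by irreducible representations $\pi$ on $O$-lattices. We take these $\pi$ pairwise inequivalent under twisting and write $\bar\pi$ for the semisimplified reduction. The form $e_\pi$ is $O$-valued by its Fourier expansion. Let $e_{\pi,d}$ be its component of degree $d$, and $m_\pi$ the number of $t$ with $\pi_t\simeq\pi$. The function $L(\pi\otimes\pi'^\vee,T)\in O[[T]]$ is a polynomial if $\pi\neq\pi'$. For $\pi=\pi'$ it is a polynomial divided by $(1-T^{m_\pi})(1-(qT)^{m_\pi})$.

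A sequence $\pi_1,\dots,\pi_s$ gives a map
\[
\iota_{\pi_1,\dots,\pi_s}:O[t_1^{\pm1},\dots,t_s^{\pm1}]\to H_O,\qquad t_1^{i_1}\cdots t_s^{i_s}\mapsto e_{\pi_1,i_1}*\cdots*e_{\pi_s,i_s}.
\]
It is Hecke-linear if the Hecke algebra acts on the source through $\sum_a(\pi_a)_{t_a}$, and the source is then a finitely generated Hecke module. We use two facts from \cite{Ka} and \cite[\S\S4.1, 4.3]{KSV}.
\begin{itemize}
\item[(S1)] The images of the maps $\iota$ span $H_K$.
\item[(S2)] We have $\iota_{\pi,\pi'}(Qu)=\iota_{\pi',\pi}(Pu)$ for all $u$, where the variables $t,t'$ are attached to $\pi,\pi'$ on both sides, and $P,Q$ are Laurent polynomials with
\[
P/Q=q^{(1-g)\rk\pi\rk\pi'}\,\frac{L(\pi\otimes\pi'^\vee,t/t')}{L(\pi\otimes\pi'^\vee,t/qt')}.
\]
\end{itemize}

\begin{lemma}\label{lem:support}
Let $r\leqslant n$, and let $M$ be a quotient module of $H_O^{(r)}$ without $O$-torsion. If $M\otimes K$ is spanned by the images of some of the maps $\iota_{\pi_1,\dots,\pi_s}$, then each point of $\Supp M$ has the form $\sum_a(\bar\pi_a)_{y_a}$ for one of these sequences.
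\end{lemma}

\begin{proof}
For large $N$, the module $M\simeq\lambda^NM$ lies in the sum of these images.
\end{proof}

In particular, every point of $\Supp H_k^{(r)}$ is a semisimple representation.

\subsection{The Rankin--Selberg form}

Let $I$ be the set of irreducible representations of $\pi_1(X)$ over $k$ of rank at most $n$, and put $\overline X=X\otimes\overline\FF_q$. By the cohomological formula for $L$-functions \cite{De},
\begin{equation}\label{eq:form}
(\sigma,\tau):=-\operatorname{ord}_{T=1}L(\sigma^\vee\otimes\tau,T)=h^0-h^1+h^2,
\end{equation}
where $h^i$ is the multiplicity of $1$ as a root of the characteristic polynomial of Frobenius on $H^i(\overline X,\sigma^\vee\otimes\tau)$.

By Clifford theory, $\sigma\in I$ restricts to $\pi_1(\overline X)$ as a sum of $m=m_\sigma$ distinct irreducible representations, which Frobenius permutes cyclically. We have $m\leqslant n<\ell$, and $\sigma_y\simeq\sigma$ if and only if $y^m=1$.

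\begin{prop}\label{prop:form}
The form \eqref{eq:form} is symmetric and satisfies \eqref{eq:cartan}. If $\sigma\neq\tau$ in $I$ and $(\sigma,\tau)=0$, then $\Ext^1_{\pi_1(X)}(\sigma,\tau)=0$.
\end{prop}

\begin{proof}
Since $q=1$ in $k$, Poincar\'e duality is Frobenius-invariant. This gives the symmetry. For $\sigma\neq\tau$ we have $h^0=h^2=0$. If also $h^1=0$, the Hochschild--Serre sequence shows that $\Ext^1$ vanishes. For $\sigma=\tau$ we have $h^0=h^2=1$ because $\ell\nmid m$. Finally, $h^1$ is then even, since the cup product gives a symplectic form on the generalized eigenspace.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Assume that $\ell\mid q-1$ and $\ell>2n$. A semisimple representation $\rho:\pi_1(X)\to GL_n(\overline\FF_\ell)$ is the eigensystem of an unramified cusp form modulo $\ell$ if and only if it is a positive root for the form \eqref{eq:form}. This gives a bijection between the positive roots of rank $n$ and the cusp eigenforms for $GL_n$ up to scalars.
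\end{thm}

Section \ref{sec:proof} contains the proof. We first draw some consequences.

\begin{cor}
(a) For $\sigma\neq\tau$ in $I$, of total rank at most $n$, the sum $\sigma+\tau$ is cuspidal if and only if $L(\sigma^\vee\otimes\tau,1)=0$.

(b) The trivial representation of rank $n\geqslant2$ is cuspidal if and only if $\ell$ divides $|\Pic^0(X)|$.
\end{cor}

\begin{proof}
The sum $\sigma+\tau$ is a root exactly when $(\sigma,\tau)<0$. The multiple $n\sigma$ is a root exactly when $\sigma$ is not real. For the trivial character this means that the numerator of the zeta function vanishes at $1$ in $k$.
\end{proof}

\begin{cor}\label{cor:lift}
A reducible positive root which is the reduction of an unramified cusp form of characteristic $0$ is fundamental. In particular, each real root of rank at most $n$ outside $I$ is cuspidal and has no such lift.
\end{cor}

\begin{proof}
Let $\rho=\bar\pi'$ and let $\sigma$ be a constituent. By \S\ref{sec:simple}, $\sigma$ is a twist of some $\bar\pi$ of smaller rank. Then $L(\pi^\vee\otimes\pi',T)$ is a polynomial, so $(\sigma,\rho)\leqslant0$. A real root has $(\rho,\rho)=2$ and cannot be fundamental.
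\end{proof}

\begin{cor}
Let $g\geqslant2$, and let $q$ be any prime power prime to $\ell$. Every semisimple $\rho$ of rank less than $\ell/2$ becomes cuspidal over a constant field extension of degree prime to $\ell$.
\end{cor}

\begin{proof}
After such an extension, $q=1$ in $k$, the constituents of $\rho$ are geometrically irreducible, and all Frobenius eigenvalues on $H^*(\overline X,\rho^\vee\otimes\rho)$ equal $1$. Then $(\sigma,\tau)=(2-2g)\rk\sigma\rk\tau<0$ for all constituents, so $\rho$ is fundamental.
\end{proof}

\subsection{Example: genus one}

Let $g=1$. Modulo $\ell$, the numerator of the zeta function is $(1-\alpha T)(1-\alpha^{-1}T)$. Let $e$ be the order of $\alpha\in k^\times$. A geometrically nontrivial character has $L$-function $1$. So the connected component of a character $\sigma$ in $I$ is the cycle $\sigma,\sigma_\alpha,\dots,\sigma_{\alpha^{e-1}}$, of type $\widetilde A_{e-1}$. Therefore a sum of $n$ characters is cuspidal if and only if it is a string
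\[
\sigma+\sigma_\alpha+\dots+\sigma_{\alpha^{n-1}}.
\]
If $e\nmid n$, these strings are real roots, and for $n\geqslant2$ they do not lift. Up to twist there are then $|\Pic^0(X)|$ of them. This is the number of absolutely indecomposable bundles of rank $n$ and given degree in Atiyah's classification \cite{At}.

\section{Raising and lowering operators and the proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $C=\bigcup_{1\leqslant r\leqslant n}\Supp\gen^{(r)}$, a subset of $\NN[I]$ by Lemma \ref{lem:support}. In view of Propositions \ref{prop:axioms} and \ref{prop:whittaker}(a), it suffices to verify (C1)--(C4).

\subsection{The simple roots}\label{sec:simple}

We use the following theorem of Gaitsgory \cite{Ga}: \emph{if $\ell>2r$, a geometrically irreducible representation of rank $r$ over a finite field of characteristic $\ell$ is the eigensystem of a nonzero cusp form}. By Lemma \ref{lem:support}, such a representation is a twist of some $\bar\pi$. Any $\sigma\in I$ is induced from a geometrically irreducible representation over a constant field extension. Inducing a lift of the latter, we see that $\sigma$ too is a twist of some $\bar\pi$. Reducing $e_\pi$ proves (C1).

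\begin{rem}
This is the only use of \cite{Ga}, and it needs only finite coefficient fields. The rest of the proof shows that the criterion of Theorem \ref{thm:main} holds, independently of \cite{Ga}, for every $\rho$ whose constituents lift to characteristic $0$.
\end{rem}

Fix $\sigma\in I$ of rank $r$, put $m=m_\sigma$, and twist $\pi$ so that $\bar\pi=\sigma$. By Lemma \ref{lem:support}, the twists of $\sigma$ form an open and closed subset of $\Supp H_k^{(r)}$. Let $N$ be the corresponding graded direct summand of $H_k^{(r)}$. For $0<s<r$, the support of $H_k^{(s)}\otimes H_k^{(r-s)}$ consists of reducible representations. It follows that $N\subset\gen^{(r)}$, and that the projection onto $N$ kills products of functions of positive rank.

The trace of $\sigma$ does not vanish identically on elements of degree $m$. By Chebotarev's theorem, evaluation at the twist $\sigma_z$ therefore maps $A^{(r)}$ onto $k[z^{\pm m}]$. Choose $w\in A^{(r)}$ of degree $m$ with $w(\sigma)=1$. It acts invertibly on $N$. Let $\bar e=\sum\bar e_i$ be the reduction of $e_\pi$. Then $\bar e_i\in N$ and $w\bar e_i=\bar e_{i+m}$. By Proposition \ref{prop:whittaker}(a), $\bar e_i\neq0$ exactly when $i\equiv d_r\bmod m$. Likewise $e_{\pi,i}\neq0$ exactly when $i\equiv d_r\bmod m_\pi$.

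\begin{lemma}\label{lem:real}
If $\sigma$ is real, then $N$ is free of rank one over $k[w^{\pm1}]$, with generator $\bar e_{d_r}$.
\end{lemma}

\begin{proof}
The function $L(\sigma\otimes\sigma^\vee,T)$ has a pole at every $m$th root of unity. By the description of the poles in \S\ref{sec:eigensystems}, we get $m_\pi=m$, and no $\pi'\neq\pi$ reduces to a twist of $\sigma$. Thus the nonzero $e_{\pi,i}$ have nonzero reductions, and the quotient of $H_O^{(r)}$ by their span has no $O$-torsion. By Lemma \ref{lem:support} its support contains no twist of $\sigma$. So the $\bar e_i$ span $N$.
\end{proof}

\subsection{Connectedness}

We prove (C2). Let $\rho=\rho'+\rho''$, with $\rho',\rho''$ of positive ranks $r',r''$. Suppose that $\sigma\neq\tau$ and $(\sigma,\tau)=0$ for all constituents $\sigma$ of $\rho'$ and $\tau$ of $\rho''$. Let $H_\rho$ be the completion of $H_O^{(r'+r'')}$ at $\rho$, and $M$ the completion of $H_O^{(r')}\otimes H_O^{(r'')}$ at $(\rho',\rho'')$. Consider the product map
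\[
\mu:M\to H_\rho.
\]
Modulo $\lambda$, the $(\rho',\rho'')$-component of $\Delta_0$ is a left inverse to $\mu$. Indeed, $\Delta_0$ is multiplicative and Hecke-linear. Since $\rho'$ and $\rho''$ have no common constituent, the only term of $\Delta_0h'\cdot\Delta_0h''$ in that component is $h'\otimes h''$. As $H_\rho$ has no $O$-torsion, the cokernel of $\mu$ has none either.

We show next that the cokernel is torsion. By (S1), $H_\rho\otimes K$ is spanned by the images of the maps $\iota_{\pi_1,\dots,\pi_s}$, completed at the points $y$ with $\sum_a(\bar\pi_a)_{y_a}=\rho$. By Proposition \ref{prop:form} there are no extensions between constituents of $\rho'$ and of $\rho''$. So, as in Ribet's lemma \cite{Rib}, a lattice whose reduction involves both kinds of constituents is a direct sum. Hence each $(\bar\pi_a)_{y_a}$ is contained in $\rho'$ or in $\rho''$.

Take two adjacent factors of different kinds. The denominators of the $L$-functions in (S2) are units at $y$, because the two reductions are not isomorphic. Their numerators are then units as well, by \eqref{eq:form}. So we may exchange these factors without changing the completed image. After moving all the factors belonging to $\rho'$ to the left, we see that this image lies in the image of $\mu$.

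Therefore $\mu$ is surjective, and $\Delta_0$ is injective on $H_\rho/\lambda H_\rho$. Since its component of ranks $(r',r'')$ kills cusp forms, $\rho\notin C$.

\subsection{Zeros of $L$-functions and brackets}

We keep the notation of \S\ref{sec:simple}. For a representation $\rho$ put
\[
\Lb(\rho,T)=\prod_{x,a}\det\bigl(1-T^{\deg x}z_{x,a}\,\rho^\vee(\Fr_x)\bigr)^{-1}.
\]
The coefficient of $T^j$ is a Hecke operator of rank $r$ and degree $j$. The value of the series at $\sigma$ is $L(\sigma\otimes\rho^\vee,T)$.

Let $f$ be a cusp eigenform with eigensystem $\rho$, and write $\Lb(\rho,T)^{-1}=\sum\mu_jT^j$. For $h\in N$ the bracket $[h,f]\in\widehat\gen$ is defined degree by degree. If $h$ has degree $d_r-j$ with $j$ large, then Proposition \ref{prop:whittaker}(b) gives $\Wh(f*h)=0$ and
\begin{equation}\label{eq:tail}
\Wh([h,f])=c\,\Wh(\mu_jh),
\end{equation}
where $c\in k^\times$ is the constant such that $f^\Omega=cf$.

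The module $\overline N=N/(w-1)N$ is finite-dimensional, with support $\{\sigma\}$. Let $R$ be the image of the Hecke algebra in $\End\overline N$. It is a local Artinian ring.

\begin{lemma}\label{lem:regular}
Let $\rho\in C$, and suppose that $\rho+\sigma$ is not cuspidal. Then the image of $\Lb(\rho,T)^{-1}$ in $R[[T]]$ is a rational function without pole at $T=1$.
\end{lemma}

\begin{proof}
Choose a Hecke operator which kills all cusp forms of rank $\rk\rho+r$ and is nonzero at $\rho+\sigma$. Specializing $\rk\rho$ of its variables at $\rho$, we obtain $a\in A^{(r)}$ with $a(\sigma)\neq0$ and $[aN,f]=0$. The support of $N/aN$ is finite and avoids $\sigma$. So $[p(w)N,f]=0$ for a polynomial $p$ with $p(1)\neq0$.

For homogeneous $h\in N$, the sequence $\Wh([w^{-i}h,f])$ thus satisfies the recurrence given by $p$. Define a functional on $\overline N$ by $\overline\Wh(h)=\sum_i\Wh(w^ih)$. By \eqref{eq:tail}, the series $\overline\Wh(\Lb(\rho,T)^{-1}h)$ is rational and regular at $1$. We may replace $h$ by $a'h$ for any Hecke operator $a'$. The functionals $\overline\Wh\circ a'$ span the dual of $\overline N$, by Proposition \ref{prop:whittaker}(a). The lemma follows.
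\end{proof}

Reducing modulo the maximal ideal of $R$, we find that $(\sigma,\rho)\geqslant0$ in the situation of the lemma. This proves the first case of (C3). The second case uses the nilpotent elements of $R$.

\begin{lemma}\label{lem:pole}
The image of $\Lb(\sigma,T)$ in $R[[T]]$ is a rational function with a pole at $T=1$.
\end{lemma}

\begin{proof}
Let $e^\vee$ be the normalized cusp eigenform of $\pi^\vee$, and put
\[
\langle h,e^\vee\rangle=\sum_V\frac{h(V)e^\vee(V)}{|\Aut V|}.
\]
This functional of $h$ is a Hecke eigenfunctional with eigenvalues $\pi$. In particular, it has the same value on all nonzero $e_{\pi,i}$.

Write $\Lb(\pi,T)=\sum c_dT^d$ and $\nu_d=d-r^2(g-1)$. For large $d$, every $V$ in the support of $e_{\pi,d_r+d}$ has $\dim\Hom(\Omega^{r-1},V)=\nu_d$. The Rankin--Selberg formula (see \cite[Introduction]{Ly}) expresses $c_d(\pi)$ as a sum over pairs $\Omega^{r-1}\hookrightarrow V$. It gives
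\[
c_d(\pi)=q^*(q^{\nu_d}-1)\langle e_{\pi,d_r+d},e^\vee\rangle,
\]
where $q^*$ is a power of $q^{1/2}$. Consequently, for large $d$ and all $h\in H_K^{(r)}$ of degree $i$,
\begin{equation}\label{eq:rs}
c_dh=q^*(q^{\nu_d}-1)\langle h,e^\vee\rangle\,e_{\pi,i+d}.
\end{equation}
Indeed, this holds for $h=e_{\pi,i}$. On the image of any other map $\iota$ both sides vanish, since $\Lb(\pi,T)$ acts there as a polynomial. Now apply (S1).

We have $(q^{\nu_d}-1)/(q-1)\equiv\nu_d\bmod\lambda$. Taking $d$ with $\ell\nmid\nu_d$ and $\bar e_{i+d}\neq0$, we see that $(q-1)\langle\,\cdot\,,e^\vee\rangle$ is $O$-valued on $H_O^{(r)}$. Its reduction $\varphi$ is nonzero. In fact $e^\vee(V)$ is a unit for some $V$, which must be indecomposable, and then $|\Aut V|=q^a(q^b-1)$ with $1\leqslant b\leqslant r<\ell$. Modulo $\lambda$, formula \eqref{eq:rs} reads
\[
c_dh=\nu_d\,\varphi(h)\,\bar e_{i+d}.
\]
All nonzero $\bar e_{i+d}$ have the same nonzero image in $\overline N$. So the series is rational, with a double pole at $1$.
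\end{proof}

Suppose now that $(\sigma,\sigma)=0$, that $s\sigma\in C$, and that $(s+1)\sigma$ is not cuspidal. Expand $\Lb=\Lb(\sigma,T)$ in $R((T-1))$. Its reduction is a unit of $k[[T-1]]$. By Lemma \ref{lem:regular}, $\Lb^s$ is a unit of $R[[T-1]]$. As $\ell\nmid s$, Hensel's lemma gives a unit $u\in R[[T-1]]$ with $u^s=\Lb^s$ and with the same reduction as $\Lb$. Then $\Lb/u$ is a unipotent $s$th root of unity, so $\Lb=u$. This contradicts Lemma \ref{lem:pole} and completes the proof of (C3).

\subsection{The lowering operators}

Assume from now on that $\sigma$ is real. Put $\Lambda=k[w^{\pm1}]$, with $w=z^m$, and $e=\bar e_{d_r}$. By Lemma \ref{lem:real}, $N=\Lambda e$, and Hecke operators act on $N$ by their values at $\sigma_z$. For $b\in\Lambda$, let $\varphi_b$ be the functional which projects onto $N$ and sends $ae$ to the constant coefficient of $ab/m$. We extend it by zero to functions of rank other than $r$. Define operators on $\widehat\gen$ by
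\[
E_ah=[ae,h],\qquad F_bh=(\varphi_b\otimes1)\,\delta'h.
\]
For $c=\sum c_iz^i\in\Lambda$ put $\hb(c)=m^{-1}\sum c_i\hb_i$, where
\[
\hb_0=(2-2g)\,r\cdot\rk,\qquad
\hb_i=\sum_{j\deg x=i}\deg x\cdot\tr\sigma(\Fr_x^{-j})\,P_{x,j}\quad(i\neq0).
\]
The value of $\hb_i$ at an eigensystem $\rho$ is the alternating trace of $\Fr^i$ on $H^*(\overline X,\sigma^\vee\otimes\rho)$. For $i>0$ this is the trace formula, for $i<0$ it follows by Poincar\'e duality, and for $i=0$ it is the formula for the Euler characteristic. Hence
\begin{equation}\label{eq:weight}
\hb(c)(\rho)=\sum_y(\sigma_y,\rho)\,c(y),
\end{equation}
where $y$ runs over $k^\times$ modulo $m$th roots of unity.

\begin{prop}\label{prop:commutators}
On cusp forms of rank at most $n$ the following hold.

(a) With $c^\star(z)=\sum_y(\sigma_y,\sigma)c(yz)$, we have
\[
[\hb(c),E_a]=E_{c^\star a},\qquad[\hb(c),F_b]=-F_{c^\star b}.
\]

(b) If $\varphi_b$ vanishes on the Hecke module generated by $h$, then $[E_a,F_b]h=\hb(ab)h$.
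\end{prop}

\begin{proof}
(a) The bracket and $\delta'$ are Hecke-linear, and the operators $P_{x,j}$ and $\rk$ are additive on tensor products. By \eqref{eq:weight}, $\hb(c)$ acts on $N$ by $c^\star$.

(b) Apply $\varphi_b\otimes1$ to \eqref{eq:cocycle} with $f=ae$, and use \eqref{eq:torsion}. The functional $\varphi_b$ kills brackets of two functions of positive rank, as well as $h$ and all $P_{x,j}h$. The three terms on the right of \eqref{eq:cocycle} therefore give, respectively,
\begin{gather*}
E_aF_bh-\sum_{x,\ j>0}\deg x\cdot\varphi_b(P_{x,j}f)\,P_{x,-j}h,\\
-\sum_{x,\ j>0}\deg x\cdot\varphi_b(P_{x,-j}f)\,P_{x,j}h,\qquad\qquad-\varphi_b(f)\,\hb_0h.
\end{gather*}
Their sum is $E_aF_bh-\hb(ab)h$. The left side gives $F_bE_ah$.
\end{proof}

\subsection{The reflections}

We now isolate the twist $z=1$. Let $\Pc$ be the polynomial ring over $k$ in the $P_{x,j}$. It maps onto the Hecke algebra modulo $\lambda$ in all ranks up to $2n$. Let $\Vc_\rho\subset\widehat\gen^{(\rk\rho)}$ be the generalized eigenspace of $\rho$. Take $h\in\Vc_\rho$ with $\rk\rho\leqslant n$. The space $\Pc h$ is finite-dimensional. The two maps
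\[
\Lambda\otimes\Pc h\to\widehat\gen,\qquad a\otimes v\mapsto E_av,\qquad b\otimes v\mapsto F_bv,
\]
are $\Pc$-linear if $P_{x,j}$ acts on the source by $\pm P_{x,j}(\sigma_z)\otimes1+1\otimes P_{x,j}$. The source is finitely generated over $\Pc$, with support $\{\rho\pm\sigma_z\}$.

Only finitely many of these points are cuspidal. Indeed, the curve $\rho+\sigma_z$ meets each orbit of twisting in a finite set. Also, $\rho-\sigma_z$ has the traces of a representation of rank $\rk\rho-r$ only if $\sigma_z$ is a constituent of $\rho$. So both maps have finite-dimensional image. It follows that $E_ah$ and $F_bh$ depend only on the classes of $a$ and $b$ modulo a nonzero ideal of $\Lambda$.

Give $\Lambda$ the topology defined by its nonzero ideals. Its completion is $\prod_{u\in k^\times}k[[w-u]]$. Let $\eps$ be the idempotent of the factor $u=1$. Taking $a$ and $b$ close to $\eps$, we obtain operators
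\[
E:\Vc_\rho\to\Vc_{\rho+\sigma},\qquad F:\Vc_\rho\to\Vc_{\rho-\sigma}.
\]
Say that $v$ has \emph{weight} $\nu\in k$ if $\hb(c)v=\nu v$ for all $c$ close to $\eps$.

\begin{lemma}\label{lem:sl2}
(a) A cusp eigenform with eigensystem $\rho$ has weight $(\sigma,\rho)$.

(b) The operators $E$ and $F$ change weights by $2$ and $-2$.

(c) If $v\in\Vc_\rho$ has weight $\nu$ and $\rho\neq\sigma$, then $[E,F]v=\nu v$.

(d) If $f$ is a cusp eigenform with eigensystem $\rho$ and $(\sigma,\rho)\geqslant0$, then $Ef=0$.

(e) $E\Vc_\sigma=0$.
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:weight}. If $c$ is close to $\eps$, then $c^\star\eps$ is close to $2\eps$, which gives (b).

For (c) we check the hypothesis of Proposition \ref{prop:commutators}(b). Only the case $\rk\rho=r$ needs an argument. Choose $P\in\Pc$ with $Pv=0$ and $P(\sigma)\neq0$. Any $b$ close to $\eps$ is divisible by $P(\sigma_z)$, and then $\varphi_b$ vanishes on $\Pc v$.

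For (d), the two-sided sequence $\Wh(E_{w^{-i}}f)$ satisfies a nontrivial linear recurrence, because $E_af$ vanishes on a nonzero ideal. By \eqref{eq:tail}, for large $i$ it is proportional to the coefficient of $T^{mi}$ in $L(\sigma\otimes\rho^\vee,T)^{-1}$. This is a rational function of $T^m$ without pole at $1$. A two-sided recurrent sequence satisfies every recurrence satisfied by its tail. So there is a polynomial $p$ with $p(1)\neq0$ such that $\Wh(E_af)=0$ for $a\in p(w)\Lambda$. By Proposition \ref{prop:whittaker}(a), $E_af=0$ for these $a$, and they include all $a$ close to $\eps$.

For (e), apply this to $f=\bar e=\sum_iw^ie$ and take homogeneous components. We find that $[N,N]$ is a quotient of $k[w_1^{\pm1},w_2^{\pm1}]/p(w_1/w_2)$. Its support therefore does not contain $2\sigma$. For $v\in\Vc_\sigma$, all homogeneous components of $v$ lie in $N$, so those of $Ev$ lie in $[N,N]$. Since $Ev\in\Vc_{2\sigma}$, it is zero.
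\end{proof}

We can now prove (C4). Let $f$ be a cusp eigenform with eigensystem $\rho\neq\sigma$, and put $\nu=(\sigma,\rho)$. There is nothing to prove if $\nu=0$.

Suppose $\nu>0$. Then $\nu\leqslant2n<\ell$. By Lemma \ref{lem:sl2},
\[
EF^jf=j(\nu-j+1)\,F^{j-1}f,
\]
provided that none of $\rho,\rho-\sigma,\dots,\rho-(j-1)\sigma$ equals $\sigma$. If $\rho=s\sigma$ with $s\geqslant2$, this applies for $j\leqslant s-1$ and gives $EF^{s-1}f\neq0$, contrary to (e). So $\rho$ is not a multiple of $\sigma$. The formula then applies for all $j\leqslant\nu$ and gives $F^\nu f\neq0$. Thus $s_\sigma\rho=\rho-\nu\sigma$ lies in $C$.

Suppose $\nu<0$ and $\rk s_\sigma\rho\leqslant n$. Again $\rho$ is not a multiple of $\sigma$. Let $i$ be maximal such that $v=F^if\neq0$. Then $\sigma$ occurs at least $i$ times in $\rho$, so $i+|\nu|\leqslant n$. The vector $v$ is killed by $F$ and has weight $-\nu'$, where $\nu'=|\nu|+2i\leqslant2n<\ell$. Hence
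\[
FE^jv=j(\nu'-j+1)\,E^{j-1}v\qquad(1\leqslant j\leqslant i+|\nu|),
\]
and all these coefficients are nonzero in $k$. So $E^{i+|\nu|}v$ is a nonzero element of $\Vc_{s_\sigma\rho}$. This proves (C4), and with it Theorem \ref{thm:main}. \qed

\end{document}
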